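\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Event{{\mathcal E}}
\def\idmat{{\rm Id}}
\def\In{{\rm In}}
\def\Out{{\rm Out}}
\def\tr{{\rm tr}\,}
\def\RR{{\mathcal R}}
\def\LL{{\mathcal L}}
\newcommand{\eps}{\varepsilon}

\title{The oriented Kesten--McKay law for random signings of deterministic expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d$ be a large fixed integer, and consider any sequence of $d$-regular directed expanders of large girth. We put independent random signs on the edges and prove that the empirical spectral distribution of the signed adjacency matrix converges to the oriented Kesten--McKay law. The graph is deterministic, and each row carries only $d$ random bits. The theorem extends to non-degenerate weights bounded away from zero and infinity, with no density or arithmetic assumption. It determines the limiting distribution of the new eigenvalues of random $2$-lifts and of random abelian lifts. The main new ingredient is a method for excluding exponentially small singular values. By means of an auxiliary polynomial, we turn such singular values into an approximate algebraic relation between entries of the resolvent, continue this relation to a point outside the spectrum, and disprove it there.
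\end{abstract}

\noindent
{\small {\bf AMS 2020 Classification:} primary: 60B20, 15B52, 05C50; secondary: 05C48, 46L54.}

\tableofcontents

\section{Introduction}

Let $d$ be a fixed integer, and let $M$ be the adjacency matrix of a $d$-regular directed graph on $[n]:=\{1,\dots,n\}$, that is, a $0/1$ matrix with all row and column sums equal to $d$. A {\it random signing} of $M$ is obtained by replacing its ones with independent uniform signs. For an $n\times n$ matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_n$, put $\mu_A:=\frac1n\sum_i\delta_{\lambda_i}$. We study $\mu_A$ when $A$ is a random signing of a {\it deterministic} matrix $M$ and $n\to\infty$.

For undirected graphs, the limiting spectrum is determined by the local geometry. McKay \cite{McKay} showed that every sequence of $d$-regular graphs with few short cycles obeys the Kesten--McKay law. The directed counterpart of this law is the {\it oriented Kesten--McKay law} $\mu_d$, with density
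$$
 \frac{d^2(d-1)}{\pi(d^2-|z|^2)^2},\qquad |z|\leq\sqrt d .
$$
It is the Brown measure of the $d$-regular directed tree \cite[Example~5.5]{HL}. Eigenvalues of non-normal matrices, however, are not continuous under local convergence: deleting one edge of a long directed cycle moves all of them from the unit circle to the origin. In Girko's method \cite{Girko} this instability appears as the problem of bounding the small singular values of $A-z$, and the known approaches to it rely on randomness. It is natural to ask how much randomness is needed.

For the uniformly random $d$-regular digraph, convergence to $\mu_d$ was conjectured in \cite{BC}. When $d\to\infty$ the rescaled limit is the circular law, see \cite{Cook-w, Cook, BCZ}. The case of slowly growing $d$ was settled by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY3}, using their bound for the smallest singular value \cite{LLTTY1} and their structural theorem for almost null vectors \cite{LLTTY2}. In bounded average degree, Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that the directed Erd\H os--R\'enyi graph has a limiting spectral law. Adhikari and Dembo \cite{AD} reduced the conjecture for fixed $d\geq 3$ to an estimate of the smallest singular value, and He and Huang \cite{HH} recently proved it for all $d\geq 2$.

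All these results use the randomness of the graph. The proof in \cite{HH}, for example, rests on equidistribution over finite fields and on counting in the configuration model. Matrices with a deterministic pattern of non-zero entries are less well understood, see the survey \cite{T}. Circular laws for them have been obtained when the number of random entries per row tends to infinity, see \cite{CHNR, Han, HS}. Random signings of fixed undirected graphs of bounded degree have been studied mainly through their norms, in connection with constructions of expanders \cite{BL, MOP}.

We show that, on a good expander, one random bit per edge is enough. Below, the {\it girth} of a digraph is that of the underlying undirected multigraph, and $\mathbf 1=(1,\dots,1)^T$.

\begin{theor}[Random signings]\label{main}
There is an absolute constant $d_0$ with the following property. Fix $d\geq d_0$. Let $M_n$ be adjacency matrices of $d$-regular digraphs on $n\to\infty$ vertices, of girth at least $6\ln\ln n$, such that
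$$
 \Big\|M_n-\frac dn\mathbf 1\mathbf 1^T\Big\|\leq \frac{d}{\ln^5 d}.
$$
Let $A_n$ be a random signing of $M_n$. Then $\mu_{A_n}$ converges weakly in probability to $\mu_d$.
\end{theor}

The hypotheses hold for explicit Cayley digraphs of ${\rm PSL}_2(\mathbb F_q)$, see Remark~\ref{LPS}. The general form of the result is Theorem~\ref{general}. It allows a few short cycles, and it covers independent weights which need not be centered or real. To our knowledge, no limiting spectral law was previously known for non-symmetric sign matrices on a deterministic expander of bounded degree.

Given a finite abelian group $\Gamma$, the {\it random $\Gamma$-lift} of a digraph has vertex set $[n]\times\Gamma$. Each edge $(i,j)$ receives an independent uniform label $g_{ij}\in\Gamma$ and is replaced with the edges $(i,g)\to(j,g+g_{ij})$, $g\in\Gamma$. The lift inherits the $n$ eigenvalues of the base, and its other eigenvalues are called {\it new}.

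\begin{cor}[Random abelian lifts]\label{lifts}
Let $M_n$ be as in Theorem~\ref{main}, and let $\Gamma_n$ be arbitrary non-trivial finite abelian groups. Then the empirical distribution of the new eigenvalues of the random $\Gamma_n$-lift converges weakly in probability to $\mu_d$.
\end{cor}

Theorem~\ref{main} follows from two estimates. By Theorem~\ref{wegner}, the expected number of singular values of $A_n-z$ in $[0,\eta]$ is at most $C(n\eta^\gamma+1)$, for some $\gamma>0$. By Theorem~\ref{smallest}, the smallest singular value is at least $e^{-o(n)}$ with high probability, for most $z$. The assumption that $d$ is large is used in Sections~\ref{s:steep} and~\ref{s:interm}, and we do not treat small degrees. We obtain no rate of convergence. We now describe the three parts of the proof.

\medskip

\noindent{\bf Steep vectors and intermediate singular values.}
As in \cite{LLTTY1, LLTTY2}, we first show that the non-increasing rearrangement of an almost null vector cannot decay quickly. In our model a union bound over all supports of a given size is too expensive, so we work with connected components of the support. It follows that left and right almost null vectors meet on many edges. Resampling one row then shows that the number of small singular values has a geometric tail. A tail bound of this kind, with transpositions in place of resampling, appears in \cite{HH}.

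\medskip

\noindent{\bf Resonances and the auxiliary polynomial.}
Conditioning on all rows but one cannot give a probability bound below $2^{-d}$, while we need $o(1)$. We start with a reduction used by He and Huang \cite{HH}. A tiny singular value can be removed by boundedly many local moves. Hence, if tiny singular values were typical, the reverse moves would create them from well conditioned matrices, and by supersaturation many such {\it resonances} would occur at once.

In \cite{HH} the resonances are excluded arithmetically. We use instead their dependence on $z$. For $2t$ moves, the resonances say that a $2t\times 2t$ compression of $(A_n-z)^{-1}$ is exponentially close to a certain algebraic variety. We construct a polynomial $F$ which vanishes to order $t^2$ on this variety, although it has degree only $O(t)$ as a polynomial in {\it minors}. Every minor of the resolvent, whatever its size, is a rational function of $z$ with denominator $\det(A_n-z)$. So we get a rational function of degree $O(tn)$ which is as small as $e^{-ct^2n}$ on a set of substantial area. For large $t$, it must then be small outside the spectrum as well. The construction of $F$ is a dimension count in the tradition of Thue and Siegel; compare \cite{CZ}.

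\medskip

\noindent{\bf The resolvent outside the spectrum.}
At a point far from the spectrum, the resolvent is a convergent sum over walks. We prove that a random compression of it satisfies no fixed polynomial relation, even approximately. The off-diagonal entries of the compression tend to zero, and their scales are not known. We normalize them with the help of the estimate for steep vectors. After this, resampling the weights along a few random paths adds independent non-degenerate increments, and a polynomial Littlewood--Offord inequality applies.

\section{Preliminaries}

For $x\in\C^n$, the sequence $x_1^*\geq\dots\geq x_n^*$ lists the moduli of its coordinates. We write $e_i$ for the coordinate vectors, $H^\dagger$ for the adjoint of a matrix $H$, and $\row_i(H)$ for its $i$-th row. Singular values are listed in {\it increasing} order, $\tau_1(H)\leq\dots\leq\tau_n(H)$, and
$$
 N_H(\eta):=|\{l:\,\tau_l(H)\leq\eta\}|.
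$$
Put $\Out(i):=\{j:\,M_{ij}=1\}$ and $\In(J):=\{i:\,\Out(i)\cap J\neq\emptyset\}$.

From now on $M=M_n$ is the adjacency matrix of a $d$-regular digraph satisfying the following conditions.
\begin{itemize}
\item[(G1)] $\|M-\frac dn\mathbf 1\mathbf 1^T\|\leq d/\ln^5d$.
\item[(G2)] Every set of $s\leq\ln^2n$ vertices spans at most $3s/2$ edges.
\item[(G3)] For each fixed $r$, the underlying undirected multigraph has $o(n)$ cycles of length at most $r$.
\end{itemize}
Fix $b\in(0,1)$ and $B\geq1$. We consider $A=(M_{ij}\xi_{ij})$, where the weights $\xi_{ij}$ are independent complex random variables, whose laws may depend on $i,j,n$, and
\begin{equation}\label{weights}
 1\leq|\xi_{ij}|\leq B,\qquad \sup_{w\in\C}\Prob\{|\xi_{ij}-w|\leq b\}\leq 1-b .
\end{equation}
All these assumptions are invariant under transposition, and $\|A\|\leq Bd$. We always assume that $d$ is fixed and large in terms of $b,B$, and that $n$ is large. Positive constants $c,C$ may depend on $d,b,B$. Set
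$$
 \alpha:=\ln^{-4}d,\quad n_0:=\lceil\alpha n\rceil,\quad p:=2\log_2d,\quad z_0:=2Bd,\quad \DD:=\{z:\,|z|\leq z_0\}.
$$

\subsection{Edge count statistics}

A {\it random walk} $v_0,v_1,\dots$ starts at a uniform vertex and moves at each step to a uniform out-neighbor. Every $v_l$ is uniform on $[n]$.

\begin{lemma}\label{mixing}
Let $I,J\subset[n]$.
\begin{itemize}
\item[(a)] If $|J|\leq\alpha n$, then $|\In(J)|\geq|J|/(2\alpha)$.
\item[(b)] If $|J|\geq\alpha n/2$, then all but at most $\alpha n/4$ vertices have at least $\alpha d/4$ out-neighbors in $J$.
\item[(c)] For a random walk, $\Prob\{v_0\in I,\,v_R\in J\}\geq|I||J|/n^2-2^{-R}$.
\end{itemize}
\end{lemma}

\begin{proof}
The numbers $d_i:=|\Out(i)\cap J|$ have average $d|J|/n$, and (G1) gives
$$
 \sum_i\big(d_i-d|J|/n\big)^2\leq \alpha^2d^2|J|/\ln^2d .
$$
In case (a) we get $\sum_id_i^2\leq2\alpha d^2|J|$, and we apply the Cauchy--Schwarz inequality to $\sum_id_i=d|J|$. In case (b), at most $8\alpha n/\ln^2d$ indices satisfy $d_i<d|J|/(2n)$. Part (c) holds because $\|(M/d)^R-\mathbf 1\mathbf 1^T/n\|\leq2^{-R}$.
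\end{proof}

\subsection{Anti-concentration}

Kleitman \cite{Kl} proved that, for $k$ vectors of norm at least $\rho$ in a Hilbert space, their sum with independent uniform signs falls in a given open ball of radius $\rho$ with probability at most $2^{-k}\binom{k}{\lfloor k/2\rfloor}\leq(k+1)^{-1/2}$. We will apply this with $k$ a sum of $m$ independent indicators of mean at least $\delta$. Comparison with the binomial law gives $\Exp(k+1)^{-1}\leq(\delta m)^{-1}$, hence
\begin{equation}\label{binom}
 \Exp\,(k+1)^{-1/2}\leq(\delta m)^{-1/2}.
\end{equation}

\begin{lemma}\label{LO}
Let $\xi_1,\dots,\xi_m$ be independent and satisfy \eqref{weights}. Let $y_1,\dots,y_m\in\C^n$ have Euclidean norms at least $\rho>0$. Then for every $y\in\C^n$,
$$
 \Prob\Big\{\Big\|y+\sum_j\xi_jy_j\Big\|_2\leq b\rho/3\Big\}\leq(bm)^{-1/2}.
$$
\end{lemma}

\begin{proof}
Take independent copies $\xi_j'$ and condition on the unordered pairs $\{\xi_j,\xi_j'\}$. The sum becomes a fixed vector plus a randomly signed sum of the vectors $(\xi_j-\xi_j')y_j/2$. Each of these has norm at least $b\rho/2$ with probability at least $b$. Apply Kleitman's bound and \eqref{binom}.
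\end{proof}

The next lemma uses the decoupling argument of Costello, Tao and Vu \cite{CTV}.

\begin{lemma}\label{polyLO}
Let $\Delta_1,\dots,\Delta_m$ be i.i.d.\ random vectors in a finite-dimensional complex space. Assume that every affine complex hyperplane has probability at most $1-\delta$. Then every non-zero polynomial $F$ of degree at most $k$ satisfies
$$
 \Prob\{F(\Delta_1+\dots+\Delta_m)=0\}\leq\kappa(m,k,\delta),
$$
where $\kappa$ depends only on its three arguments and tends to $0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
It is enough to consider $\deg F=k\geq1$ and $m\geq k$. Let $\beta$ be the symmetric $k$-linear form associated with the leading homogeneous part of $F$. Split the sum into $k$ blocks $S_1,\dots,S_k$ of at least $m':=\lfloor m/k\rfloor$ terms each, and take independent copies $S_j'$. Applying the Cauchy--Schwarz inequality $k$ times, we bound $\Prob\{F(\sum_jS_j)=0\}^{2^k}$ by the probability that $F$ vanishes at all $2^k$ sums in which some of the $S_j$ are replaced with $S_j'$. On that event, taking the alternating sum gives
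$$
 \beta(S_1-S_1',\dots,S_k-S_k')=0 .
$$
For a non-zero linear form $\ell$, the variable $\ell(S_j-S_j')$ is a sum of at least $m'$ independent symmetric variables, each non-zero with probability at least $\delta$. By Kleitman's bound and \eqref{binom}, it vanishes with probability at most $(\delta m')^{-1/2}$. Substituting the arguments of $\beta$ one at a time, we see that the displayed event has probability at most $k(\delta m')^{-1/2}$.
\end{proof}

\subsection{Polynomials in one variable}

\begin{lemma}\label{onevar}
Let $f$ be a non-zero polynomial of degree at most $k$, and let $0<\rho\leq1$.
\begin{itemize}
\item[(a)] If $z$ is uniform in $\DD$ and $\zeta$ is uniform in the disc of radius $\rho$ around $z$, then $\Exp\big|\ln|f(\zeta)|-\ln|f(z)|\big|\leq\rho k$.
\item[(b)] If $\Omega\subset\{|\zeta|\leq3Bd\}$ has area at least $\rho^2$, then $|f(z_0)|\leq(C/\rho)^k\sup_\Omega|f|$.
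\end{itemize}
\end{lemma}

\begin{proof}
For (a), it suffices to take $f(z)=z-\lambda$. With $w:=\zeta-z$, the difference is at most $\int_0^1\rho\,|z+sw-\lambda|^{-1}ds$. Here $w$ is independent of $z$, and $\Exp|z-\lambda'|^{-1}\leq2/z_0\leq1$ for every $\lambda'$.

For (b), it suffices to show for each root $\lambda$ that the average of $\ln|\zeta-\lambda|$ over $\Omega$ is at least $\ln|z_0-\lambda|-\ln(C/\rho)$. If $|\lambda|\geq6Bd$, this holds pointwise. Otherwise $|z_0-\lambda|\leq8Bd$, and the average is at least the average over the disc of area $\rho^2$ centered at $\lambda$, which equals $\ln(\rho/\sqrt\pi)-1/2$.
\end{proof}

\subsection{Moves}

A {\it move} is a random pair $\omega=(i,h)$, independent of $A$, where $i$ is uniform on $[n]$ and, given $i$, the row vector $h$ has the law of $\row_i(A)$. Put
$$
 u:=h-\row_i(A),\qquad A^\omega:=A+e_iu .
$$
The move is {\it proper} for $A$ if $\|u\|_\infty\geq b$. The {\it reverse move} is $\bar\omega:=(i,\row_i(A))$. The pair $(A^\omega,\bar\omega)$ has the same law as $(A,\omega)$, and $\bar\omega$ is proper for $A^\omega$ exactly when $\omega$ is proper for $A$.

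\begin{lemma}\label{row}
Fix $A$, $i$, $x\in\C^n$ and $w\in\C$. With probability at least $b^2$ over $h$, the move is proper and $|w+ux|\geq b\max_{j\in\Out(i)}|x_j|$.
\end{lemma}

\begin{proof}
Let $j$ attain the maximum, and take another $j'\in\Out(i)$. We have $|u_{j'}|\geq b$ with probability at least $b$. Now condition on all coordinates of $h$ except $h_j$ and use \eqref{weights} again.
\end{proof}

Given $K$ independent moves $(i_a,h_a)$, let $U$ be the $K\times n$ matrix with rows $u_a:=h_a-\row_{i_a}(A)$, and let $V$ be the $n\times K$ matrix with columns $e_{i_a}$. The {\it compression} of the resolvent associated with these moves is
$$
 W(z):=U(A-z)^{-1}V .
$$
Put $\chi(z):=\det(A-z)$. For $I,J\subset[K]$ of equal size, Schur's formula gives
\begin{equation}\label{minors}
 \chi(z)\det W(z)_{I,J}=\pm\det\begin{pmatrix}A-z&V_{\cdot,J}\\ U_{I,\cdot}&0\end{pmatrix}.
\end{equation}
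The right-hand side is a polynomial in $z$ of degree at most $n$.

\section{Steep vectors}\label{s:steep}

We say that a non-zero vector $x$ is {\it steep at $s$} if $s\leq\alpha n$ and $s$ maximizes $k^px_k^*$ over $1\leq k\leq2\alpha n$. Let $\Event$ be the event that, for every $z\in\DD$, for both $H=A-z$ and $H=(A-z)^T$, and for every $s$ and every $x$ which is steep at $s$,
$$
 (Hx)_s^*\geq b\,x_s^*/4 .
$$

\begin{theor}\label{steep}
We have $\Prob(\Event)\geq1-n^{-2}$.
\end{theor}

\begin{proof}
By symmetry, we consider only $H=A-z$. Let $x$ be steep at $s$, normalized so that $x_s^*=1$. Let $S_0\subset S_1\subset S_2$ index its $\lfloor s/d\rfloor$, $s$ and $2s$ largest coordinates. By the maximality of $s$,
$$
 |x_j|\leq d^p\ \ (j\notin S_0),\qquad |x_j|\geq1\ \ (j\in S_1),\qquad |x_j|\leq2^{-p}=d^{-2}\ \ (j\notin S_2).
$$
Call two vertices {\it related} if both belong to $\{i\}\cup\Out(i)$ for some $i$. This defines a graph of maximal degree at most $(d+1)^2$. Decompose $S_2$ into connected components in this graph. The sets $\In(J)$ of distinct components $J$ are disjoint, and
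\begin{equation}\label{local}
 \Big|(Hx)_i-\sum_{j\in J}A_{ij}x_j\Big|\leq 3B/d\qquad\mbox{for all } i\in\In(J)\setminus J.
\end{equation}
Put $J_0:=J\cap S_0$ and $J_1:=J\cap S_1$, and call $J$ {\it balanced} if
\begin{equation}\label{balanced}
 |J|+d|J_0|\leq6|J_1|.
\end{equation}
The left-hand sides sum to at most $3s$, so balanced components contain at least $s/2$ elements of $S_1$. It is therefore enough to find, for each balanced $J$, at least $2|J_1|$ indices $i\in\In(J)$ with $|(Hx)_i|\geq b/4$.

\smallskip\noindent
{\it Case 1: $|J|\leq\ln n$.} Let $I'$ be the set of vertices with at least two out-neighbors in $J$, and let $m$ be the number of edges from $I'\cup J$ to $J$. Since $|I'\cup J|\leq(d+1)\ln n\leq\ln^2n$, condition (G2) gives
$$
 2|I'|\leq m\leq\tfrac32(|I'|+|J|).
$$
Hence $|I'|\leq3|J|$ and $m\leq6|J|\leq36|J_1|$. So at least $(d-36)|J_1|$ edges entering $J_1$ start outside $I'\cup J$. Their starting points are distinct, and for each of them the sum in \eqref{local} has a single term, of modulus at least $1$. This case requires no randomness.

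\smallskip\noindent
{\it Case 2: $|J|>\ln n$.} Let $I:=\In(J_1)\setminus(\In(J_0)\cup J)$. By Lemma~\ref{mixing}(a) and \eqref{balanced},
$$
 |I|\geq\frac{|J_1|}{2\alpha}-6|J_1|\geq\frac{|J_1|}{3\alpha}\geq\frac{|J|}{18\alpha}.
$$
For $j\in J\setminus J_0$, let $w_j$ be a nearest point to $x_j$ in the square lattice of mesh $d^{-2}$. Then $|w_j|\leq d^p+1$, and $|w_j|\geq1/2$ on $J_1\setminus J_0$.

Fix any quadruple $(J,J_0,J_1,w)$ which can arise in this way. The sums $\sum_{j\in J\setminus J_0}A_{ij}w_j$, $i\in I$, are independent. Each contains a term with $j\in J_1\setminus J_0$, so it exceeds $b/2$ in modulus with probability at least $b$. By Chernoff's inequality, at least $b|I|/2\geq2|J_1|$ of the sums do so, except with probability
$$
 \exp(-b|I|/8)\leq\exp\big(-b|J|\ln^4d/144\big).
$$
For the corresponding indices, \eqref{local} gives $|(Hx)_i|\geq b/2-4B/d\geq b/4$.

Since $J$ is connected, the number of quadruples with $|J|=k$ is at most
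$$
 n\,\big(e(d+1)^2\big)^k\,3^k\,(3d^{p+2})^{2k}\leq n\exp(7k\ln^2d).
$$
For large $d$, the total exceptional probability is at most $\sum_{k>\ln n}ne^{-4k}\leq n^{-2}/2$. The exceptional event does not depend on $z$ or $x$, which completes the proof.
\end{proof}

\begin{cor}\label{gradual}
Assume that $\Event$ holds. Let $H$ be $A-z$ or $(A-z)^T$ with $z\in\DD$, and let $x\in\C^n$.
\begin{itemize}
\item[(a)] For all $k\leq n$, we have $(k/n)^px_k^*\leq x_{n_0}^*+4\|Hx\|_2/(b\sqrt n)$.
\item[(b)] Suppose that $Hx$ has at most $L$ non-zero coordinates and that $m^px_m^*>L^px_1^*$ for some $m\leq2\alpha n$. Then $(k/n)^px_k^*\leq x_{n_0}^*$ for all $k\leq n$.
\end{itemize}
\end{cor}

\begin{proof}
We may assume that $x\neq0$ and $k\leq2\alpha n$. Let $s$ maximize $s^px_s^*$ in this range. If $s>\alpha n$, then $(s/n)^px_s^*\leq x_{n_0}^*$. Otherwise $x$ is steep at $s$, so
$$
 0<x_s^*\leq4(Hx)_s^*/b\leq4\|Hx\|_2/(b\sqrt s),
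$$
which gives (a). Under the assumptions of (b) we have $s>L$, hence $(Hx)_s^*=0$, and the second alternative is impossible.
\end{proof}

In particular, on $\Event$ every eigenvector of $A$ satisfies $x_k^*\leq(n/k)^px_{n_0}^*$. This is an analogue of the first assertion of \cite[Corollary~1.2]{LLTTY2}.

\section{Intermediate singular values}\label{s:interm}

\begin{theor}\label{wegner}
Let $\gamma:=1/(2p+1)$. For all $z\in\DD$ and $0<\eta\leq1$,
$$
 \Exp\,N_{A-z}(\eta)\leq C(n\eta^\gamma+1).
$$
\end{theor}

In this section we fix $z$ and $\eta$, and write $H:=A-z$, $N:=N_H(\eta)$, $\theta:=3\eta/b$,
$$
 \RR:=\eta^2(H^\dagger H+\eta^2)^{-1},\qquad \LL:=\eta^2(HH^\dagger+\eta^2)^{-1}.
$$

\begin{lemma}\label{spread}
There is $C_1=C_1(d,b)$ such that, if $\Event$ holds and $N\geq C_1n\eta^\gamma$, then each of the matrices $\RR$ and $\LL$ has at least $\alpha n/2$ diagonal entries which are not smaller than $\theta$.
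\end{lemma}

\begin{proof}
We treat $\RR$; for $\LL$, replace $H$ with $H^T$. Suppose that the conclusion fails. Let $\Pi$ be the orthogonal projection onto the span of the right singular vectors with singular values at most $\eta$. Then $\Pi\preceq2\RR$. Put $x:=\Pi g$, where $g$ is a standard complex Gaussian vector, so that $x_j$ is Gaussian with variance $\Pi_{jj}$. Let $\sigma:=N/n$.

Since $\Pi_{jj}\leq1$ and $\tr\Pi=N$, at least $N/2$ indices satisfy $\Pi_{jj}\geq\sigma/2$. For each of them, $\Prob\{|x_j|^2<\sigma/20\}\leq1/10$. By Markov's inequality, $x_{\lceil N/4\rceil}^*\geq\sqrt{\sigma/20}$ with probability at least $4/5$.

Next, $\|Hx\|_2\leq2\eta\sqrt n$ with probability at least $3/4$. Finally, the expected number of indices with $\RR_{jj}<\theta$ and $|x_j|^2\geq16\theta/\alpha$ is at most $\alpha n/8$. Fewer than $\alpha n/2$ indices have $\RR_{jj}\geq\theta$, so $x_{n_0}^*\leq4\sqrt{\theta/\alpha}$ with probability at least $3/4$.

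Some $x$ has all three properties. For it, Corollary~\ref{gradual}(a) gives
$$
 (\sigma/4)^p\sqrt{\sigma/20}\leq4\sqrt{\theta/\alpha}+8\eta/b\leq C\sqrt\eta .
$$
This contradicts $\sigma\geq C_1\eta^\gamma$ if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wegner}]
Let $H_i$ be $H$ with its $i$-th row replaced by zero, and put $\RR^{(i)}:=\eta^2(H_i^\dagger H_i+\eta^2)^{-1}$. Then
$$
 \RR^{(i)}\succeq\RR,\qquad N\leq N_{H_i}(\eta)\leq N+1 .
$$
By the Schur complement formula,
\begin{equation}\label{schur}
 \LL_{ii}=\frac{\eta^2}{\eta^2+\|\row_i(H)(\RR^{(i)})^{1/2}\|_2^2}.
\end{equation}
Fix an integer $k\geq C_1n\eta^\gamma$. Let $\Event_i$ be the event that $N_{H_i}(\eta)\geq k$ and that $\RR^{(i)}_{jj}\geq\theta$ for at least $\alpha d/4$ indices $j\in\Out(i)$. It does not depend on the $i$-th row of $A$.

The $j$-th row of $(\RR^{(i)})^{1/2}$ has squared norm $\RR^{(i)}_{jj}$. If $\LL_{ii}\geq\theta$, then the norm in \eqref{schur} is at most $\eta/\sqrt\theta=b\sqrt\theta/3$. Thus Lemma~\ref{LO} yields
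$$
 \Prob\big(\Event_i\cap\{\LL_{ii}\geq\theta\}\big)\leq\frac{2}{\sqrt{b\alpha d}}\,\Prob(\Event_i)\leq\frac{2}{\sqrt{b\alpha d}}\,\Prob\{N\geq k-1\}.
$$
By Lemmas~\ref{spread} and~\ref{mixing}(b), on $\Event\cap\{N\geq k\}$ the event on the left occurs for at least $\alpha n/4$ indices $i$. Summing over $i$, we obtain
$$
 \Prob\{N\geq k\}\leq\frac{8}{\alpha\sqrt{b\alpha d}}\,\Prob\{N\geq k-1\}+n^{-2}\leq\frac12\,\Prob\{N\geq k-1\}+n^{-2}.
$$
Summation over $k\leq n$ completes the proof.
\end{proof}

\section{The resolvent outside the spectrum}

\begin{theor}[Absence of algebraic relations]\label{generic}
Fix $K\geq1$ and a non-zero polynomial $F$ on $\C^{K\times K}$. Let $W$ be the compression associated with $K$ independent moves. Then
$$
 \Prob\big\{\mbox{all the moves are proper and }|F(W(z_0))|\leq e^{-n}\big\}\longrightarrow0 .
$$
\end{theor}

Constants in this section may also depend on $K$ and $F$. Write
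\begin{equation}\label{neumann}
 G:=(A-z_0)^{-1}=-\sum_{l\geq0}z_0^{-l-1}A^l .
\end{equation}
The absolute row and column sums of the $l$-th term are at most $2^{-l}/z_0$.

By (G3), we can choose $r=r(n)\to\infty$ so slowly that, for any fixed number of independent uniform vertices, their undirected $r$-neighborhoods are disjoint trees with probability $1-o(1)$. Call a realization of $(A,U,V)$ {\it admissible} if $\Event$ holds, all the moves are proper, and the $r$-neighborhoods of $i_1,\dots,i_K$ are disjoint trees. In the next two lemmas we fix an admissible triple. All estimates are uniform over such triples.

\subsection{Normalization}

\begin{lemma}\label{normal}
There are invertible $K\times K$ matrices $S,T$ of norm at most $Cn^p$ with the following property. Let $\varphi_v$ be the columns of $SUG$ and $\psi_v$ the rows of $GVT$, where $v\in[n]$. Then for all $L\geq1$ and $y\in\C^K$,
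\begin{equation}\label{tight}
 |\{v:\,\|\psi_v\|_\infty>L\}|\leq KL^{-1/p}n,\qquad |\{v:\,|\psi_vy|\geq\|y\|_\infty\}|\geq\alpha n,
\end{equation}
and the same holds with $\varphi_v^T$ in place of $\psi_v$.
\end{lemma}

\begin{proof}
We first show that every vector of the form $x=GVy$ or $x=(UG)^Ty$ satisfies
\begin{equation}\label{harnack}
 x_k^*\leq(n/k)^p\,x_{n_0}^*\qquad\mbox{for all }k\leq n .
\end{equation}
Assume that $\|y\|_\infty=|y_a|=1$. Then $\|x\|_\infty\leq1$ by \eqref{neumann}. The vector $(A-z_0)x$, respectively $(A-z_0)^Tx$, has at most $Kd$ non-zero coordinates.

Fix $l\geq1$. In the first case, consider the $d^l$ vertices $v$ from which a directed path of length $l$ leads to $i_a$. In the second case, choose $j\in\Out(i_a)$ with $|(u_a)_j|\geq b$ and consider the $d^l$ endpoints $v$ of directed paths of length $l$ from $j$. For each such $v$, this path is the only walk of length less than $r$ contributing to $x_v$ through \eqref{neumann}. Hence
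$$
 x_{d^l}^*\geq bz_0^{-l-1}-o(1).
$$
Since $d^p>z_0$, Corollary~\ref{gradual}(b) applies with $L=Kd$ and $m=d^l$ for a large fixed $l$. This proves \eqref{harnack}.

Now put $q(y):=(GVy)_{n_0}^*$. This function is continuous and absolutely homogeneous, and \eqref{harnack} gives
$$
 q(y)\geq n^{-p}\|GVy\|_\infty\geq cn^{-p}\|y\|_\infty .
$$
As in the construction of an Auerbach basis, let $T$ maximize $|\det T|$ among the matrices whose columns lie in the compact set $\{q\leq1\}$. Then $T$ is invertible and $\|T\|\leq Cn^p$. Applying \eqref{harnack} to the columns of $GVT$ gives the first inequality in \eqref{tight}.

For $y\neq0$, replacing the $a$-th column of $T$ with $Ty/q(Ty)$ multiplies the determinant by $y_a/q(Ty)$. By maximality, $q(Ty)\geq\|y\|_\infty$, which is the second inequality. The matrix $S^T$ is constructed in the same way from $(UG)^T$.
\end{proof}

\subsection{Resampling along a path}

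Let $v_0,\dots,v_R$ be a random walk. For $1\leq l\leq R$, take a fresh independent copy $\xi_l'$ of the weight of the edge $(v_{l-1},v_l)$, and put $\delta_l:=\xi_l'-A_{v_{l-1}v_l}$. Define the random $K\times K$ matrix
\begin{equation}\label{increment}
 \Delta:=\sum_{l=1}^R\delta_l\,\varphi_{v_{l-1}}\psi_{v_l}
 +\sum_{1\leq l<l'\leq R}z_0^{\,l-l'}\,\delta_l\,\xi_{l+1}'\cdots\xi_{l'-1}'\,\delta_{l'}\;\varphi_{v_{l-1}}\psi_{v_{l'}} .
\end{equation}
We will see that $\Delta$ describes the effect of the fresh weights on $SW(z_0)T$. For fixed $R$, the laws of $\Delta$ form a tight family, by \eqref{tight}.

\begin{lemma}\label{nondeg}
There are $R\geq2$ and $c_1,\delta>0$, independent of $n$, such that for every $w\in\C$ and every $K\times K$ matrix $\Lambda$ with $\max_{a,a'}|\Lambda_{aa'}|=1$,
$$
 \Prob\{|\tr(\Lambda\Delta)-w|\geq c_1\}\geq\delta .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{normal}, at least $\alpha n$ vertices $v$ satisfy $\|\Lambda\varphi_v\|_\infty\geq1$. For each of them, at least $\alpha n$ vertices $v'$ satisfy $|\psi_{v'}\Lambda\varphi_v|\geq1$. Choose $L$ with $2KL^{-1/p}\leq\alpha^2/2$. Then at least $\alpha^2n^2/2$ of these pairs have both $\varphi_v$ and $\psi_{v'}$ in the polydisc of radius $L$.

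Partition the polydisc into a bounded number of cells, so small that $\psi\Lambda\varphi$ varies by at most $1/2$ on each product of two cells. By the pigeonhole principle, there are $I,J\subset[n]$ with $|I||J|\geq2c_0n^2$ such that $|\psi_{v'}\Lambda\varphi_v|\geq1/2$ on $I\times J$. Here $c_0>0$ does not depend on $\Lambda$ or $n$. Choose $R\geq2$ with $2^{-R}\leq c_0$. By Lemma~\ref{mixing}(c),
$$
 \Prob\{|\psi_{v_R}\Lambda\varphi_{v_0}|\geq1/2\}\geq c_0 .
$$

Given the walk, $\tr(\Lambda\Delta)-w$ is a multilinear polynomial in $\xi_1',\dots,\xi_R'$. Its coefficient of $\xi_1'\cdots\xi_R'$ is $\beta:=z_0^{1-R}\psi_{v_R}\Lambda\varphi_{v_0}$. Applying \eqref{weights} to one variable at a time, we see that its modulus is at least $b^R|\beta|$ with probability at least $b^R$. So we may take $c_1:=b^Rz_0^{1-R}/2$ and $\delta:=c_0b^R$.
\end{proof}

\subsection{Proof of Theorem~\ref{generic}}

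Fix $m$. Take $m$ independent random walks of length $R$ with fresh weights, and let $A'$ be obtained from $A$ by putting the fresh weights on the traversed edges. With probability $1-o(1)$, the $r$-neighborhoods of their starting points and of $i_1,\dots,i_K$ are disjoint trees. We work on this event, which does not depend on the weights. On it the rows $i_1,\dots,i_K$ are untouched, so $(A',U,V)$ has the same law as $(A,U,V)$.

Put $G':=(A'-z_0)^{-1}$. By Theorem~\ref{steep}, it suffices to show that along every sequence of admissible triples,
\begin{equation}\label{goal}
 \limsup_{n\to\infty}\Prob\big\{|F(UG'V)|\leq e^{-n}\,\big|\,A,U,V\big\}\leq\kappa(m,\deg F,\delta),
\end{equation}
with $\kappa$ from Lemma~\ref{polyLO}. Indeed, we can then let $m\to\infty$.

Let $E:=A'-A$. Two applications of the resolvent identity give
$$
 G'=G-G(E-EG'E)G .
$$
The matrix $E$ is supported on pairs of vertices of the $m$ paths. A directed walk of length at most $r-R$ between two such vertices must follow one of the paths. So, by the expansion \eqref{neumann} for $G'$, the entries of $G'$ between these vertices are as follows, up to $o(1)$. For two vertices $v_s,v_{s'}$ of the same path with $s\leq s'$, the entry is $-z_0^{s-s'-1}\xi_{s+1}'\cdots\xi_{s'}'$. All other entries are zero. Using \eqref{increment} and the first inequality in \eqref{tight}, we get
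$$
 S\,UG'V\,T=S\,UGV\,T-X_n,\qquad X_n=\Delta_1+\dots+\Delta_m+o(1),
$$
where $\Delta_1,\dots,\Delta_m$ are independent copies of $\Delta$ and the error tends to zero in probability.

Thus $F(UG'V)=F_n(X_n)$, where
$$
 F_n(X):=F(UGV-S^{-1}XT^{-1}).
$$
Let $a_n$ be the largest modulus of a coefficient of $F_n$. Fix a matrix $X_0$ at which the leading homogeneous part of $F$ is non-zero. Evaluating the leading homogeneous part of $F_n$ at $SX_0T$, whose norm is at most $Cn^{2p}$, shows that $a_n\geq cn^{-2p\deg F}$. In particular, $e^{-n}/a_n\to0$.

Every subsequence has a further subsequence along which $F_n/a_n$ converges to a non-zero polynomial $F_\infty$ and the law of $\Delta$ converges weakly. By Lemma~\ref{nondeg}, the limit law gives mass at most $1-\delta$ to each affine hyperplane. Along this subsequence, $F_n(X_n)/a_n$ converges in distribution to $F_\infty$ evaluated at a sum of $m$ independent samples from the limit law. Now \eqref{goal} follows from Lemma~\ref{polyLO}. \qed

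\section{The smallest singular value}

In this section $z$ is uniform in $\DD$ and independent of everything else. Almost surely, it is not an eigenvalue of any of the matrices considered.

\begin{theor}\label{smallest}
For every $\eps>0$, we have $\Prob\{\tau_1(A-z)\leq e^{-\eps n}\}\to0$.
\end{theor}

\subsection{The auxiliary polynomial}

We regard the constant $1$ as the minor of size zero.

\begin{lemma}\label{aux}
For every large $t$ there is a non-zero polynomial $F(X,Y)$ in the entries of two $t\times t$ matrices with the following properties.
\begin{itemize}
\item[(a)] $F$ is a linear combination of products of $200t$ factors, each a minor of $X$ or of $Y$.
\item[(b)] Let $L\geq1\geq\theta$. Suppose that the entries of $X$, $Y$ and of two vectors $a,a'\in\C^t$ have modulus at most $L$, and that
$$
 |X_{kl}Y_{kl}-a_ka_l'|\leq\theta\qquad\mbox{for all }k,l\leq t .
$$
Then $|F(X,Y)|\leq C_t\,L^{100t^2}\theta^{t^2}$, where $C_t$ depends only on $t$.
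\end{itemize}
\end{lemma}

\begin{proof}
Order the entries of $X$ row by row, and order monomials lexicographically. The leading monomial of a minor is then the product of its diagonal entries. Any set of positions on one of the $2t-1$ diagonals $\{(k,l):\,l-k={\rm const}\}$ is the main diagonal of a square submatrix. Therefore every monomial in $X$ with all exponents at most $50$ is the leading monomial of a product of $50(2t-1)$ minors.

Choosing one product for each such monomial, we get $51^{t^2}$ linearly independent polynomials of degree at most $50t^2$. Multiply them by their counterparts in $Y$. The products span a space $\mathcal F$ of dimension $51^{2t^2}=2601^{t^2}$, whose elements satisfy (a) and have degree at most $100t^2$.

Let $X\circ Y$ denote the entrywise product. Each $F\in\mathcal F$ can be written uniquely as
$$
 F(X,Y)=\sum_{\nu\in\Z^{t\times t}}X^{\nu_+}\,Y^{\nu_-}\,F_\nu(X\circ Y),
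$$
where $\nu_\pm$ are the positive and negative parts of the multi-index $\nu$, and each non-zero $F_\nu$ satisfies $\|\nu\|_1+2\deg F_\nu\leq100t^2$. We require that, for every $\nu$, the polynomial
$$
 F_\nu\big((a_ka_l'+Z_{kl})_{k,l}\big)
$$
in the variables $a,a',Z$ contain no monomial of degree less than $t^2$ in $Z$. This requirement implies (b).

It remains to count these homogeneous linear conditions on $F$. There are at most
$$
 2^{t^2}\binom{101t^2}{t^2}\leq(202e)^{t^2}
$$
relevant multi-indices $\nu$, at most $\binom{2t^2}{t^2}\leq4^{t^2}$ monomials in $Z$, and at most $(50t^2+1)^{2t}$ monomials in $a,a'$. Since $808e<2200$, for large $t$ the number of conditions is less than $\dim\mathcal F$. Hence there is a non-zero solution.
\end{proof}

\subsection{Resonances}

\begin{prop}\label{two}
Let $\eps>0$ and $\eps':=\eps/1000$. Take two independent moves, and put $A'':=A+e_{i_1}u_1+e_{i_2}u_2$. Then
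$$
 \Prob\big\{\mbox{both moves are proper},\ \tau_1(A-z)\geq e^{-\eps'n},\ \tau_1(A''-z)\leq e^{-\eps n}\big\}\longrightarrow0 .
$$
\end{prop}

\begin{proof}
Denote the event by $\mathcal A$, and suppose that $\Prob(\mathcal A)\geq\delta>0$ for infinitely many $n$. Let $t$ be a large integer, depending on $\delta,\eps,d,B$ only, and put $\rho:=t^{-3}$.

\smallskip\noindent
{\it Step 1: a resonance persists on a disc.} Let $W$ be the $2\times2$ compression associated with the two moves, and let $G:=(A-z)^{-1}$. We have $A''=A+VU$, so
$$
 (A''-z)^{-1}=G-GV(\idmat+W(z))^{-1}UG .
$$
Consequently, on $\mathcal A$,
$$
 \|W(z)\|\leq Ce^{\eps'n},\qquad|\det(\idmat+W(z))|\leq Ce^{(3\eps'-\eps)n}.
$$
Say that the pair of moves is {\it resonant at $\zeta$} if $\chi(\zeta)\neq0$, all entries of $W(\zeta)$ have modulus at most $e^{2\eps'n}$, and $|\det(\idmat+W(\zeta))|\leq e^{-\eps n/2}$.

By \eqref{minors}, each of the five functions in this definition is either identically zero or a ratio of two non-zero polynomials of degree at most $n$. Let $\zeta$ be uniform in the disc $D(z,\rho)$ of radius $\rho$ around $z$. If $\mathcal A$ holds but the pair is not resonant at $\zeta$, then the logarithm of the modulus of one of these functions changes by at least $\eps'n/2$ between $z$ and $\zeta$. By Lemma~\ref{onevar}(a), this has probability at most $20\rho/\eps'$.

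Call the pair {\it linked} if both moves are proper and the pair is resonant on all of $D(z,\rho)$ except a proportion at most $1/(2t^2)$. By Markov's inequality, for large $t$ the pair is linked with probability at least
$$
 \delta-40\rho t^2/\eps'\geq\delta/2 .
$$

\smallskip\noindent
{\it Step 2: many simultaneous resonances.} Take $2t$ independent moves $\omega_1,\dots,\omega_{2t}$, and from now on let $W$ be their compression. Given $(A,z)$, the moves are i.i.d. Apply Jensen's inequality once for each group of $t$ moves and once for $(A,z)$. It shows that, with probability at least $(\delta/2)^{t^2}$, all pairs $(\omega_k,\omega_{t+l})$ with $k,l\leq t$ are linked.

On this event all $2t$ moves are proper, and all $t^2$ pairs are resonant on a common set $\Omega\subset D(z,\rho)$ of area at least $\pi\rho^2/2$. Put
$$
 X_{kl}:=W_{k,t+l},\quad Y_{kl}:=W_{t+l,k},\quad a_k:=1+W_{kk},\quad a_l':=1+W_{t+l,t+l}.
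$$
Then $a_ka_l'-X_{kl}Y_{kl}$ is the determinant in the definition of resonance for the pair $(\omega_k,\omega_{t+l})$. Let $F$ be given by Lemma~\ref{aux}, and set $f(\zeta):=F(X(\zeta),Y(\zeta))$. Part (b) of that lemma, with $L=2e^{2\eps'n}$ and $\theta=e^{-\eps n/2}$, gives for large $n$
$$
 \sup_\Omega|f|\leq e^{-\eps t^2n/4}.
$$

\smallskip\noindent
{\it Step 3: continuation to $z_0$.} Minors of $X$ and of $Y$ are minors of $W$. By Lemma~\ref{aux}(a) and \eqref{minors}, the function $\chi^{200t}f$ is a polynomial of degree at most $200tn$. All eigenvalues of $A$ have modulus at most $Bd$, so $|\chi(z_0)|\geq1$, and $|\chi|\leq(4Bd)^n$ on $\Omega$. By Lemma~\ref{onevar}(b),
$$
 |f(z_0)|\leq(Ct^3)^{200tn}\,e^{-\eps t^2n/4}\leq e^{-n},
$$
provided that $t$ was chosen large enough.

Thus, for infinitely many $n$, with probability at least $(\delta/2)^{t^2}$ all the moves are proper and $|f(z_0)|\leq e^{-n}$. The matrices $X$ and $Y$ occupy disjoint entries of $W$, so $F(X,Y)$ is a fixed non-zero polynomial in the entries of $W$. This contradicts Theorem~\ref{generic}.
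\end{proof}

\begin{cor}\label{one}
For every $\eps>0$, a single move $\omega$ satisfies
$$
 \Prob\big\{\omega\mbox{ is proper},\ \tau_1(A-z)\geq e^{-\eps n/3000},\ \tau_1(A^\omega-z)\leq e^{-\eps n}\big\}\longrightarrow0 .
$$
\end{cor}

\begin{proof}
Denote this probability by $\pi_n$. Fix $(A,z,\omega)$ in the event, and take another independent move $\omega'=(i',h')$, with difference $u'$. Let $x:=(A-z)^{-1}e_{i'}$. With probability at least $b^2$, the move $\omega'$ is proper and
$$
 |1+u'x|\geq b/(4Bd).
$$
Indeed, if $\max_{j\in\Out(i')}|x_j|\geq1/(4Bd)$, this follows from Lemma~\ref{row}. Otherwise $|u'x|\leq1/2$ for every $h'$. For such a move, the Sherman--Morrison formula gives
$$
 \|(A^{\omega'}-z)^{-1}\|\leq Ce^{2\eps n/3000}\leq e^{\eps n/1000}.
$$
The triple $(A^{\omega'},\bar\omega',\omega)$ is distributed as $A$ together with two independent moves. Unless $\omega$ and $\omega'$ act on the same row, both $\bar\omega'$ and $\omega$ are proper for $A^{\omega'}$, and applying them produces $A^\omega$. So the probability in Proposition~\ref{two} is at least $b^2\pi_n-1/n$.
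\end{proof}

\subsection{Proof of Theorem~\ref{smallest}}

Put $p':=2p+3$. We first show that one move can remove one small singular value.

\begin{lemma}\label{lift}
Fix a realization of $A$ in $\Event$ and a point $z\in\DD$, and put $H:=A-z$. Let $1\leq l<n$, and suppose that $0<\tau_1(H)\leq n^{-p'}\tau_{l+1}(H)$. Then, with probability at least $c_2:=\alpha b^2/2$, a move $\omega$ is proper and
$$
 \tau_l(A^\omega-z)\geq n^{-p'}\tau_{l+1}(H).
$$
\end{lemma}

\begin{proof}
Let $x,y$ be unit vectors with $Hx=\tau_1(H)y$ and $H^\dagger y=\tau_1(H)x$. We have $\tau_1(H)\leq3Bd\,n^{-p'}$. Corollary~\ref{gradual}(a) with $k=1$, applied to $x$ and to $\bar y$, gives $x_{n_0}^*,\,y_{n_0}^*\geq n^{-p-1}$.

By Lemma~\ref{mixing}(b), at least $\alpha n/2$ vertices $i$ satisfy $|y_i|\geq n^{-p-1}$ and have an out-neighbor $j$ with $|x_j|\geq n^{-p-1}$. By Lemma~\ref{row}, with probability at least $c_2$ the move is proper and
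$$
 |y_i|\,|ux|\geq bn^{-2p-2}.
$$

The matrix $H^\circ:=H-\tau_1(H)yx^\dagger$ has singular values $0,\tau_2(H),\dots,\tau_n(H)$. Its right and left null vectors are $x$ and $y^\dagger$. Hence $\widetilde H:=H^\circ+e_iu$ satisfies
$$
 |\det\widetilde H|=|y_i|\,|ux|\prod_{k\geq2}\tau_k(H).
$$
By interlacing, $\tau_k(\widetilde H)\leq\tau_{k+1}(H)$ for $k<n$. Also $\tau_n(\widetilde H)\leq5Bd$. Using these bounds for all $k\neq l$, we get $\tau_l(\widetilde H)\geq cn^{-2p-2}\tau_{l+1}(H)$. Finally, $\|A^\omega-z-\widetilde H\|=\tau_1(H)\leq n^{-p'}\tau_{l+1}(H)$, and the claim follows for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smallest}]
Fix an integer $K\geq1$ and put $\eta:=n^{-1/\gamma}$. By Theorem~\ref{wegner} and Markov's inequality, $\Prob\{\tau_{K+1}(A-z)\leq\eta\}\leq C/K$. Since $K$ is arbitrary, it suffices to prove that the event
$$
 \mathcal B:=\{\tau_1(A-z)\leq e^{-\eps n},\ \tau_{K+1}(A-z)>\eta\}
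$$
has probability $o(1)$.

Let $A^{(0)}=A,A^{(1)},\dots,A^{(K)}$ be obtained by successive independent moves, and put $H^{(k)}:=A^{(k)}-z$. Each $A^{(k)}$ has the law of $A$. Suppose that
$$
 \tau_{K+1-k}(H^{(k)})\geq n^{-p'k}\eta ,
$$
as is the case on $\mathcal B$ for $k=0$. If $\tau_1(H^{(k)})\geq n^{-p'(k+1)}\eta$, we stop; this necessarily happens when $k=K$. Otherwise, if $A^{(k)}$ lies in $\Event$, Lemma~\ref{lift} applies with $l=K-k$. It shows that, with conditional probability at least $c_2$, the next move is proper and the displayed inequality holds for $k+1$.

Therefore, with probability at least $c_2^K\,\Prob(\mathcal B)-Kn^{-2}$, there is $k\leq K$ such that the first $k$ moves are proper and
$$
 \tau_1(H^{(0)})\leq e^{-\eps n},\qquad\tau_1(H^{(k)})\geq n^{-p'(K+1)}\eta .
$$
Put $\eps_j:=\eps/3000^j$. For large $n$, on this event there is $j<k$ with
$$
 \tau_1(H^{(j)})\leq e^{-\eps_jn},\qquad\tau_1(H^{(j+1)})>e^{-\eps_{j+1}n}.
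$$
The matrix $A^{(j)}$ is obtained from $A^{(j+1)}$ by the reverse move, which is proper. By Corollary~\ref{one}, for each $j<K$ this has probability $o(1)$. Hence $\Prob(\mathcal B)\to0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $\mathbf a$ be an element of a tracial von Neumann algebra, and let $\nu_z$ be the spectral distribution of $|\mathbf a-z|$. The {\it Brown measure} of $\mathbf a$ is the probability measure $\mu$, supported in the spectrum of $\mathbf a$, for which
$$
 \int\ln|z-w|\,d\mu(w)=\int\ln s\,d\nu_z(s)\qquad\mbox{for all }z\in\C .
$$
The $d$-regular directed tree is the Cayley digraph of the free group on $d$ generators. Its adjacency operator is a sum of $d$ free Haar unitaries, and its Brown measure is $\mu_d$ by \cite[Example~5.5]{HL}. If the edges of the tree carry bounded i.i.d.\ weights, the weighted operator also belongs to a tracial von Neumann algebra, whose trace is the expected diagonal entry at the root.

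\begin{theor}[General weights]\label{general}
For all $b\in(0,1)$ and $B\geq1$ there is $d_0(b,B)$ such that the following holds. Fix $d\geq d_0(b,B)$. Let $M_n$ satisfy {\rm (G1)--(G3)}, and let $A_n$ be obtained from $M_n$ by putting independent weights satisfying \eqref{weights} on the edges.
\begin{itemize}
\item[(a)] If all weights have modulus one, then $\mu_{A_n}\to\mu_d$ weakly in probability.
\item[(b)] If all weights have the same law, independent of $n$, then $\mu_{A_n}$ converges weakly in probability to the Brown measure of the $d$-regular directed tree with i.i.d.\ weights of this law.
\end{itemize}
\end{theor}

\begin{proof}
Let $\mathbf a$ be the operator on the tree, unweighted in case (a) and weighted in case (b). Let $\mu$ and $\nu_z$ be associated with it as above.

The normalized trace of any fixed word in $A_n$ and $A_n^\dagger$ converges in probability to the trace of the same word in $\mathbf a$ and $\mathbf a^\dagger$. Indeed, by (G3), all but $o(n)$ diagonal entries of the word are sums over closed walks in a tree. Such a walk traverses each edge equally often in both directions, so in case (a) its weight is one. In case (b) the expectations converge, and the variance is $O(1/n)$ because each diagonal entry depends only on the weights in a bounded neighborhood. Consequently, for each $z$, the empirical distribution of the singular values of $A_n-z$ converges weakly in probability to $\nu_z$.

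Let $z$ be uniform in $\DD$ and independent of $A_n$. For $0<\eta\leq1$ put
$$
 L_n(z):=\frac1n\ln|\det(A_n-z)|,\qquad L_{n,\eta}(z):=\frac1n\sum_l\ln\max\big(\tau_l(A_n-z),\eta\big).
$$
Then $L_{n,\eta}(z)$ converges in probability to $\int\ln\max(s,\eta)\,d\nu_z(s)$. As $\eta\to0$, this integral decreases to $L(z):=\int\ln|z-w|\,d\mu(w)$, which is finite almost everywhere.

Fix $\eps>0$. By Theorem~\ref{smallest}, with probability $1-o(1)$,
$$
 0\leq L_{n,\eta}(z)-L_n(z)=\frac1n\int_{e^{-\eps n}}^{\eta}N_{A_n-z}(s)\,\frac{ds}{s}.
$$
By Theorem~\ref{wegner}, the right-hand side has expectation at most $C(\eta^\gamma+\eps)$. Since $\eps$ and $\eta$ are arbitrary, $L_n(z)\to L(z)$ in probability.

The measures $\mu_{A_n}$ and $\mu$ are supported in $\{|w|\leq Bd\}$. Their logarithmic potentials $L_n$ and $L$ are therefore bounded in $L^2(\DD)$ by a deterministic constant, and so $\Exp\int_\DD|L_n-L|\to0$. For every smooth function $f$ compactly supported in the interior of $\DD$, we conclude that
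$$
 \int f\,d\mu_{A_n}-\int f\,d\mu=\frac1{2\pi}\int_\DD(\nabla^2f)\,(L_n-L)\longrightarrow0
$$
in probability. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Uniform signs satisfy \eqref{weights} with $b=1/2$ and $B=1$. Condition (G1) is assumed, and (G3) is immediate. By the Moore bound of \cite{AHL}, a graph of girth $g\geq3$ and average degree at least $3$ has at least $2^{g/2}$ vertices. Since $2^{3\ln\ln n}>\ln^2n$, condition (G2) holds as well. Apply Theorem~\ref{general}(a), with $d_0:=d_0(1/2,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lifts}]
The adjacency matrix of the lift is unitarily equivalent to the direct sum of the matrices $(M_{ij}\,\vartheta(g_{ij}))$ over the characters $\vartheta$ of $\Gamma_n$. The new eigenvalues come from the non-trivial characters. For such a character, $\vartheta(g_{ij})$ is uniform on the $m$-th roots of unity for some $m\geq2$. A disc of radius $1/2$ contains at most $\lfloor m/6\rfloor+1\leq m/2$ of these roots, so \eqref{weights} holds with $b=1/2$ and $B=1$.

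Theorem~\ref{general}(a) applies to every sequence of non-trivial characters. Hence the expected bounded Lipschitz distance between the spectral distribution of a summand and $\mu_d$ tends to zero uniformly in $\vartheta$. It remains to average over $\vartheta$.
\end{proof}

\begin{rem}[Explicit examples]\label{LPS}
Fix a large prime $\ell\equiv1\pmod4$, and put $d:=(\ell+1)/2$. Let $q\to\infty$ run over the primes $q\equiv1\pmod 4$ modulo which $\ell$ is a square. Lubotzky, Phillips and Sarnak \cite{LPS} constructed generators $s_1^{\pm1},\dots,s_d^{\pm1}$ of ${\rm PSL}_2(\mathbb F_q)$ whose Cayley graph has girth at least $2\log_\ell q$ and all non-trivial eigenvalues of modulus at most $2\sqrt\ell$. Let $n$ be the order of the group, and let $M$ be the adjacency matrix of the digraph with edges $g\to gs_j$, $j\leq d$.

We check (G1) by the multiplicity argument of Sarnak and Xue \cite{SX}. For $k:=\lceil\log_{d/2}n\rceil$,
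$$
 \tr(M^TM)^k\leq\tr(M+M^T)^{2k}\leq(2d)^{2k}+n(8d)^k\leq2(2d)^{2k}.
$$
Every non-trivial irreducible representation of the group has dimension at least $(q-1)/2\geq cn^{1/3}$. So every eigenvalue of $M^TM$ on $\mathbf 1^\perp$ has at least this multiplicity, and
$$
 \Big\|M-\frac dn\mathbf 1\mathbf 1^T\Big\|\leq(1+o(1))\,2d\,(d/2)^{-1/6}\leq3d^{5/6}.
$$
Thus Theorem~\ref{main} applies to these digraphs.
\end{rem}

\end{document}

% Add to the preamble before compiling: \def\row{{\rm Row}}
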